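\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\et}{{\text{\rm\'et}}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\map}{\operatorname{map}}

\title{Motivic telescopes over general bases}
\author{Claude}
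\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
We prove the motivic Telescope Conjecture at height one over every quasi-compact quasi-separated scheme on which $2$ is invertible: localization at Hermitian K-theory $KQ$ is a finite localization, integrally and on all motivic spectra. This expresses the $v_1$-periodic motivic stable stems of such a scheme, with finite coefficients, in terms of one Adams operation on $KQ$. At every height, we construct $v_n$-self-maps over the integers and show that the difference between their telescopes and the $K(n)$-localization comes entirely from topology. Over a field satisfying a mild finiteness condition, the two agree at the prime $p$ if and only if $n=1$ or the field has characteristic $p$. We also disprove the Telescope and Smashing Conjectures of Culver and Quigley for exotic Morava K-theories.

\tableofcontents

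\section{Introduction}

\subsection{Motivation and main theorems}

Periodic families in the stable stems are measured by telescopes of self-maps, while the computable objects are localizations at homology theories. The Telescope Conjecture \cite{Rav84} asks whether the two agree. At height one they do, by theorems of Mahowald \cite{Mah81} and Miller \cite{Mil81}, and this is why K-theory accounts for all $v_1$-periodicity in topology \cite{Bou79}. At every greater height they do not, by Burklund--Hahn--Levy--Schlank \cite{BHLS23}.

Culver and Quigley \cite{CQ21} introduced the $kq$-resolution to study the motivic version of this problem, and computed the $2$-primary $v_1$-periodic stable stems over algebraically closed fields of characteristic zero. For a general base field, they asked whether the finite localization of the sphere at $KGL\vee KW$ agrees with its Bousfield localization \cite[Sec.~6.5]{CQ21}. Here $KW=KQ[\eta^{-1}]$ is Witt theory, and $KGL\vee KW$ has the same Bousfield class as $KQ$. Our main theorem answers their question, for all motivic spectra and over general schemes. We call a motivic spectrum \emph{finite} if it lies in the thick subcategory generated by the spheres $S^{a,w}$.

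\begin{thmx}[Telescope Conjecture at height one, Theorem \ref{Thm:Main}]\label{ThmA}
Let $S$ be a quasi-compact quasi-separated scheme over $\Z[1/2]$. The $KQ$-acyclic objects of $\SH(S)$ are generated, as a localizing tensor ideal, by finite spectra defined over $\Z[1/2]$. In particular,
$$L^f_{KQ}\longrightarrow L_{KQ}$$
is an equivalence, and $L_{KQ}$ is smashing and commutes with base change.
\end{thmx}

Nothing is completed here, the base may have real points, and its residue characteristics are not inverted. The proof also identifies the localization. Fix a prime $p$. Let $g=3$ if $p=2$, and otherwise let $g$ be an odd positive integer which topologically generates $\Z_p^\times$. Write $\one=S^{0,0}$.

\begin{thmx}[$v_1$-periodic stable stems, Theorem \ref{Thm:Main}]\label{ThmB}
For $S$ as above and $k\geq 1$, there is a fiber sequence
$$L^f_{KQ}(\one/p^k)\longrightarrow KQ/p^k\xrightarrow{\ \psi^g-1\ }KQ/p^k .$$
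\end{thmx}

\begin{remark*}
Balderrama--Ormsby--Quigley \cite{BOQ23} identified the $(2,\eta)$-completed fiber of $\psi^3-1$ with the $KGL/2$-local sphere. Belmont--Isaksen--Kong \cite{BIK22} and Kong--Quigley \cite{KQ22} computed the homotopy of a connective version over various fields. Those results concern the K-theoretic side of the comparison. The new content of Theorem \ref{ThmB} is that this side sees all the $v_1$-periodicity of the sphere.
\end{remark*}

We next turn to higher heights. Call a motivic spectrum \emph{tame} if $p$, $\rho$ and $\eta$ act nilpotently on it. The basic example is
$$M=\one/p\wedge\one/\rho\wedge\one/\eta .$$
A tame finite spectrum $F$ over $\Z$ has \emph{type $\geq n$} if $v_1,\dots,v_{n-1}$ act nilpotently on the $MGL$-module $MGL\wedge F$. It has \emph{type $n$} if moreover its Betti realization $F(\C)$ has type exactly $n$. A \emph{$v_n$-self-map} is a map $v:\Sigma^{2k,k}F\to F$ which induces a positive power of $v_n$ on the $MGL$-module $MGL\wedge F$.

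\begin{thmx}[Periodicity over $\Z$, Theorem \ref{Thm:Periodicity}]\label{ThmC}
Let $n\geq1$. Every tame finite spectrum over $\Z$ of type $\geq n$ has a $v_n$-self-map defined over $\Z$. In particular, there are tame finite spectra over $\Z$ of every type $n\geq 1$.
\end{thmx}

Motivic $v_n$-self-maps were previously studied over $\C$ in \cite{CQ21}\cite{Kra18}\cite{Sta21}, and over $\R$ at height one in \cite{BGL22}.

Call a base $S$ \emph{admissible} if it is $\Spec\Z[1/N]$ for some $N\geq1$, or the spectrum of a field $k$ with $\operatorname{char}k\neq p$ and $\operatorname{cd}_pk(\sqrt{-1})<\infty$, or the spectrum of a field $k$ with $\operatorname{char}k=p$ and $[k:k^p]<\infty$. Finitely generated fields, local fields and algebraically closed fields are all admissible. We regard classical spectra, such as the $p$-local spectra $L_n^fS^0$ and $L_nS^0$, as constant motivic spectra.

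\begin{thmx}[Telescopes at all heights, Theorem \ref{Thm:Square} and Corollary \ref{Cor:Dichotomy}]\label{ThmD}
Let $F$ be a tame finite spectrum over $\Z$ of type $n\geq1$, with a $v_n$-self-map $v$. Over any admissible base $S$ there is a pullback square
\[
\begin{tikzcd}
v^{-1}F\arrow[r]\arrow[d] & L_{K(n)}F\arrow[d]\\
F\wedge L_n^fS^0\arrow[r] & F\wedge L_nS^0,
\end{tikzcd}
\]
where $K(n)$ is motivic Morava K-theory. The top map is an equivalence if and only if $n=1$ or $S$ has characteristic $p$.
\end{thmx}

Finally, Culver and Quigley defined localizations $L_{mn}$ of cellular spectra over $\C$ using wedges of ordinary and exotic Morava K-theories. Their Motivic Telescope Conjecture says that $L^f_{mn}\to L_{mn}$ is an equivalence, and their Motivic Smashing Conjecture says that $L_{mn}$ is smashing.

\begin{thmx}[Exotic heights, Theorem \ref{Thm:Exotic}]\label{ThmE}
Both conjectures fail for every $(m,n)$ other than the rational case $(0,-1)$.
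\end{thmx}

The reason is that none of these Morava K-theories detects Witt theory. Thus $KQ$ cannot be replaced by such a wedge in Theorem \ref{ThmA}.

\subsection{Analysis of telescopes}

We do not analyze the $kq$-resolution. Instead we divide a telescope into an \'etale part, which is governed by topology, and a remainder, which is governed by $MGL$. The \emph{Chow degree} of the bidegree $(a,w)$ is $a-2w$. Let $G$ be the fiber of the map from $\one$ to the $p$-complete \'etale sphere.

\begin{thmx}[Boundedness, Theorem \ref{Thm:Bound}]\label{ThmF}
Let $F$ be a tame finite spectrum over an admissible base. On any smooth scheme of finite type, the homotopy groups of $G\wedge F$ vanish in all sufficiently large Chow degrees.
\end{thmx}

Comparisons of this kind go back to Thomason \cite{Tho85}. Away from the characteristic, the \'etale descent theorem of Bachmann--Elmanto--{\O}stv{\ae}r \cite{BEO20} and the Chow--Quillen--Lichtenbaum properties of Bachmann--Burklund--Xu \cite{BBX25} are close to Theorem \ref{ThmF}. We give a proof because we need a version over $\Z$, including the real place and the fiber at $p$.

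Our basic observation is that $v_n$-self-maps have Chow degree zero, so the bound in Theorem \ref{ThmF} survives passage to the telescope. By an argument of Bachmann--Kong--Wang--Xu \cite{BKWX22}, such a bound forces the Adams--Novikov resolution to converge. Hence only the \'etale part of a telescope can fail to be $K(n)$-local. That part is locally constant over $\Z[1/p]$, so it can be examined at one complex point. Over $\C$, this is a form of the decomposition into generic and special fibers of \cite{GWX21}. The same bound lets us assemble self-maps from an \'etale self-map and a finite stage of the Adams--Novikov resolution.

For Theorem \ref{ThmA}, we must also produce enough finite $KQ$-acyclic spectra which survive inverting $\rho$ or $\eta$. For $\rho$, we adapt a construction of Bhattacharya--Guillou--Li \cite{BGL22}, which goes back to J.~Smith. For $\eta$, we combine a compactness argument with the resolution of the $\eta$-periodic sphere due to Bachmann--Hopkins \cite{BH20} and Bachmann \cite{Bac22}, which generalizes the calculation of Andrews--Miller \cite{AM17}.

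\subsection{The hypotheses on the base}

\begin{enumerate}
\item When $p$ is not invertible on the base, we use the Hopkins--Morel isomorphism at the characteristic, from the recent preprint of Bachmann--Hopkins \cite{BH26}. It enters only in the proof of Theorem \ref{ThmF}. If $\Z$ is replaced by $\Z[1/p]$ throughout, the published results \cite{Hoy15}\cite{Spi20} suffice. This gives the $p$-local form of each theorem over bases on which $p$ is invertible.
\item Theorems \ref{ThmC} and \ref{ThmD} include characteristic two. We do not prove Theorems \ref{ThmA} and \ref{ThmB} there, since the results on $KQ$ that we quote assume $2$ is invertible.
\end{enumerate}

\subsection{Outline}
Section \ref{Sec:Etale} treats \'etale realization and proves Theorem \ref{ThmF}. Section \ref{Sec:Self} constructs self-maps, and Section \ref{Sec:All} compares their telescopes with $K(n)$-localizations. Section \ref{Sec:One} proves Theorems \ref{ThmA} and \ref{ThmB}. Section \ref{Sec:Exotic} proves Theorem \ref{ThmE}.

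\subsection*{Conventions}
Smooth schemes are of finite type. A spectrum is \emph{cellular} if it is a filtered colimit of finite spectra, and $X$ is \emph{$E$-acyclic} if $E\wedge X=0$. We suppress base change from the notation. We write $DF$ for the dual of $F$, and $X(\C)$, $X(\R)$ for the Betti realizations. The classes $\rho=[-1]$ and $\eta$ have bidegrees $(-1,-1)$ and $(1,1)$. The element $v_i$ of the Lazard ring $L$ is the coefficient of $x^{p^i}$ in the $p$-series.

A tame spectrum $X$ is a retract of $X/(p^e,\rho^e,\eta^e)$ for large $e$. It therefore lies in the thick subcategory generated by the bigraded suspensions of $X\wedge M$. We also use freely that $X=0$ if $X/x=0$ and $X[x^{-1}]=0$ for some $x\in\pi_{**}\one$.

\section{The \'etale sphere and Chow degree}\label{Sec:Etale}

In this section we show that a tame finite spectrum agrees with its \'etale localization in large Chow degrees.

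\subsection{Recollection of \'etale realization}

For a scheme $V$, put $V^\circ=V[1/p]$. Let $\Sh(V^\circ)$ be the category of $p$-complete hypercomplete sheaves of spectra on the small \'etale site of $V^\circ$. The rigidity theorem \cite{Bac21}\cite{BHo21} identifies it with the $p$-complete \'etale motivic stable category of $V^\circ$. We obtain a symmetric monoidal functor
$$r:\SH(V)\to\Sh(V^\circ)$$
which commutes with base change and has a right adjoint $r_*$. It has the following standard properties; see also \cite{BEO20}.
\begin{enumerate}
\item[(R1)] For $U$ smooth over $V$, we have $\map(\Sigma^{a,w}U_+,r_*Z)\simeq\Gamma(U^\circ,r(S^{-a,-w})\wedge Z)$.
\item[(R2)] The homotopy sheaves of $r(S^{0,w}/p)$ are $\pi_*(S^0/p)\otimes\Z_p(w)$.
\item[(R3)] The sheaf $r(H\Z/p)$ is the constant sheaf $\F_p$. The unit $H\Z/p\to r_*r(H\Z/p)$ induces the usual map $H^m(U;\Z/p(w))\to H^m_\et(U^\circ;\mu_p^{\otimes w})$.
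\item[(R4)] Over $\C$, the functor $r$ is $p$-completed Betti realization.
\end{enumerate}

\begin{lem}\label{Lem:Stalks}
Let $X$ be a cellular spectrum over $\Z$ killed by a power of $p$. The homotopy sheaves of $rX$ are filtered colimits of finite locally constant sheaves, and are finite locally constant if $X$ is finite. Every stalk of $rX$ is equivalent to $X(\C)$. A global section of a homotopy sheaf vanishes if it vanishes at the complex point.
\end{lem}

\begin{proof}
Finite locally constant sheaves are closed under kernels, cokernels and extensions. Since $X$ is a retract of some $X/p^e$, the first assertion follows from (R2). All specialization maps between stalks are therefore equivalences. The rest follows from (R4), because the complex point lies over the generic point of $\Spec\Z[1/p]$.
\end{proof}

At the prime $2$, the real place makes the cohomological dimension of $\Z[1/2]$ infinite. The next lemma shows that this is harmless modulo $\rho$. For a sheaf $Z$ on $U^\circ$, let $C^\bullet(Z)$ be the cosimplicial spectrum of global sections of its Godement resolution. Let $D_m(Z)$ be the fiber of $\Gamma(U^\circ,Z)\to\Tot_mC^\bullet(Z)$.

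\begin{lem}\label{Lem:Dimension}
Let $U$ be smooth over an admissible base.
\begin{enumerate}
\item The functor $Z\mapsto\Gamma(U^\circ,Z\wedge rM)$ preserves colimits. There is a constant $c$ such that its value is $(k-c)$-connective whenever $Z/p$ is $k$-connective.
\item If $X$ is tame, there is an $N$ such that $D_{m+N}(rX)\to D_m(rX)$ is zero on homotopy groups for all $m\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
The property in (2) defines a thick subcategory of sheaves, since the constants $N$ add in a cofiber sequence. So it is enough to prove (2) for sheaves $Z\wedge rM$.

If $p$ is odd, the quasi-compact \'etale $U^\circ$-schemes have uniformly bounded $p$-cohomological dimension. Both statements then follow from the descent spectral sequence \cite[Sec.~1]{Tho85}.

Let $p=2$, and let $q:U'\to U^\circ$ be the double cover obtained by adjoining $\sqrt{-1}$. The uniform bound holds over $U'$. In particular, Postnikov towers of hypercomplete $2$-power torsion sheaves on $U^\circ$ converge. Smashing with $U'_+$ is the functor $q_*q^*$, so both statements hold with $rM\wedge U'_+$ in place of $rM$. It remains to show that $rM$ lies in the thick subcategory generated by $rM\wedge U'_+$. For this we may take $U^\circ=\Spec\Z[1/2]$.

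Let $a:\one\to S^\sigma$ be the cofiber of $U'_+\to\one$ in sheaves. The fiber of $a^e$ is a finite extension of suspensions of $U'_+$. It therefore suffices to show that $a^e\wedge rM_0$ is null for large $e$, where $M_0=\one/2\wedge\one/\rho$. This map is an element of
$$\pi_0\Gamma(U^\circ,Z_e\wedge r(\one/\rho)),\qquad Z_e=S^{e\sigma}\wedge r(DM_0\wedge\one/2).$$
The sheaf $Z_e$ is $(e-1)$-connective. Its homotopy sheaves are iterated extensions of $\F_2$, by (R2) and because $\Z_2^\times$ is a pro-$2$ group. The extension $\F_2\to q_*\F_2\to\F_2$ is classified by the Kummer class of $-1$, so $\F_2\wedge r(\one/\rho)\simeq q_*\F_2$. The global sections of this sheaf are bounded below. Using the Postnikov tower of $Z_e$, we see that the displayed group vanishes for large $e$.
\end{proof}

\begin{defin}
Over an admissible base, put $\one^\et=r_*r\one$, and let $G$ be the fiber of $\one\to\one^\et$. In characteristic $p$, this means that $\one^\et=0$ and $G=\one$.
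\end{defin}

\begin{cor}\label{Cor:Projection}
If $X$ is tame and cellular, then $X\wedge\one^\et\to r_*rX$ is an equivalence.
\end{cor}

\begin{proof}
We may assume $X=X'\wedge M$ with $X'$ cellular. The map is an equivalence for finite $X'$ by duality. Both sides preserve colimits in $X'$, by (R1) and Lemma \ref{Lem:Dimension}(1).
\end{proof}

\subsection{Chow bounded spectra}

\begin{defin}
A spectrum $X\in\SH(S)$ is \emph{Chow bounded} if for every smooth $U$ there is an integer $b(U)$ such that $[\Sigma^{a,w}U_+,X]=0$ whenever $a-2w>b(U)$.
\end{defin}

These spectra form a thick subcategory which is closed under bigraded suspension. Let $I$ be the fiber of $\one\to MGL$. Recall that $I^{\wedge m+1}\wedge X$ is the fiber of $X\to\Tot_m(MGL^{\wedge\bullet+1}\wedge X)$, and that $X$ is \emph{$MGL$-complete} if the limit of these fibers is zero. The following argument is from \cite{BKWX22}.

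\begin{lem}\label{Lem:Chow}
Let $X$ be Chow bounded with bounds $b(U)$.
\begin{enumerate}
\item The spectrum $I^{\wedge m}\wedge X$ has bounds $b(U)-m$. In particular, $X$ is $MGL$-complete.
\item If a power of $p$ kills $X$, then $Y\wedge X=0$ for every $H\F_p$-acyclic classical spectrum $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Schubert decomposition of Grassmannians, $\Sigma I$ is a filtered colimit of finite extensions of spheres $S^{2j,j}$. Smashing with such a spectrum preserves the bounds, which proves (1). For (2), each spectrum $\map(\Sigma^{2w,w}U_+,X)$ is bounded above and killed by a power of $p$. It is thus built from $H\F_p$, and its smash product with $Y$ vanishes. By compactness, this smash product is $\map(\Sigma^{2w,w}U_+,Y\wedge X)$.
\end{proof}

\subsection{The boundedness theorem}

We use three facts over an admissible base.
\begin{enumerate}
\item[(M1)] For polynomial generators $x_i$ of $L$, we have $MGL/(x_1,x_2,\dots)\simeq H\Z$ \cite{Hoy15}\cite{Spi20}\cite{BH26}. Consequently $MGL=f_0$ has a decreasing filtration with $f_k/f_{k+1}\simeq\Sigma^{2k,k}H\Z\otimes L_k$, in which $f_k$ is a colimit of spectra $\Sigma^{2j,j}MGL$ with $j\geq k$ \cite{Spi10}.
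\item[(M2)] For fixed $U$, $a$ and $w$, the group $[\Sigma^{a,w}U_+,X]$ vanishes once $X$ is sufficiently connective in the homotopy $t$-structure \cite[Sec.~3]{SS18}.
\item[(M3)] The $MGL$-completion of a bounded below spectrum is its $\eta$-completion \cite[Sec.~2]{BO22}.
\end{enumerate}

\begin{thm}\label{Thm:Bound}
If $F$ is a tame finite spectrum over an admissible base $S$, then $G\wedge F$ is Chow bounded.
\end{thm}

\begin{proof}
We may take $F=M$. Fix a smooth $U$. We prove the bound for $H\Z\wedge G\wedge M$, then for $MGL\wedge G\wedge M$, and then for $G\wedge M$.

\emph{Motivic cohomology.} By Corollary \ref{Cor:Projection} and (R3), we must bound, modulo $\rho$, the fiber of the composite
$$R\Gamma(U;\Z/p(w))\to R\Gamma(U^\circ;\Z/p(w))\to R\Gamma_\et(U^\circ;\mu_p^{\otimes w}).$$
A class of cohomological degree $m$ and weight $w$ has Chow degree $2w-m$. All three complexes are concentrated in degrees $m\geq0$, by the descriptions recalled below. So it suffices to show that both maps are equivalences modulo $\rho$ for large $w$.

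Let $U_p$ be the fiber of $U$ in characteristic $p$. If $S=\Spec\Z[1/N]$, the first map has fiber $R\Gamma(U_p;\Z/p(w-1))[-2]$, by localization \cite{Gei04}\cite{Spi18}. If $S$ is the spectrum of a field, its fiber is $R\Gamma(U_p;\Z/p(w))$. On $U_p$ we have $\Z/p(w)\simeq\Omega^w_{\log}[-w]$ \cite{GL00}. This vanishes for large $w$, because $\Omega^1_{U_p/\F_p}$ has finite rank.

Let $\epsilon$ be the map from the \'etale site of $U^\circ$ to its Zariski site. By the Beilinson--Lichtenbaum theorem \cite{Voe11}\cite{Gei04}, the second map has cofiber
$$R\Gamma_{\mathrm{Zar}}(U^\circ;\tau_{>w}R\epsilon_*\mu_p^{\otimes w}).$$
If $p$ is odd, the sheaves $R^j\epsilon_*\mu_p^{\otimes w}$ vanish for large $j$, uniformly in $w$. If $p=2$, the long exact sequence of the double cover $U'\to U^\circ$ shows that $\rho:R^{j-1}\epsilon_*\F_2\to R^j\epsilon_*\F_2$ is an isomorphism for large $j$. In both cases the cofiber vanishes modulo $\rho$ for large $w$. This gives a bound $b=b(U)$ for $H\Z\wedge G\wedge M$.

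\emph{Algebraic cobordism.} By (M1), the same $b$ is a bound for every $(MGL/f_k)\wedge G\wedge M$. It remains to see that, for fixed $a$ and $w$,
$$[\Sigma^{a,w}U_+,f_k\wedge G\wedge M]=0\qquad\text{for }k\gg0.$$
The corresponding statement for $f_k\wedge M$ follows from (M2). For $f_k\wedge\one^\et\wedge M\simeq r_*r(f_k\wedge M)$ it follows from Lemma \ref{Lem:Dimension}(1), since $r(f_k)/p$ is $2k$-connective.

\emph{The sphere.} The spectrum $M$ is $MGL$-complete by (M3), as $\eta$ is nilpotent on it. The spectrum $\one^\et\wedge M$ is $MGL$-complete by Corollary \ref{Cor:Projection} and Lemma \ref{Lem:Dimension}(1), since $r(I^{\wedge m})/p$ is $m$-connective. Hence $G\wedge M$ is the limit of a tower with layers $I^{\wedge m}\wedge MGL\wedge G\wedge M$. Each layer has bound $b$ by Lemma \ref{Lem:Chow}(1), and so does the limit.
\end{proof}

\section{Periodic self-maps over the integers}\label{Sec:Self}

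\subsection{Review of classical periodicity}

We repeatedly use an elementary fact from \cite{HS98}. In a ring in which $p$ is nilpotent,
\begin{equation}\label{Eqn:Power}
\text{if $y$ and $y'$ commute and $y-y'$ is nilpotent, then $y^{p^j}=(y')^{p^j}$ for $j\gg0$.}
\end{equation}
Applied to left and right multiplication by $y$, it shows that $y^{p^j}$ is central for $j\gg0$ if the operator $[y,-]$ is nilpotent.

\begin{thm}[{\cite{DHS88}\cite{HS98}}]\label{Thm:HS}
Let $R$ be the endomorphism ring spectrum of a classical $p$-local finite spectrum of type at least $n\geq1$. Every homogeneous element in the kernel of $\pi_*R\to MU_*R$ is nilpotent. Some central element of $\pi_*R$ maps to a positive power of $v_n\in MU_*R$.
\end{thm}

The last assertion is usually stated for Morava K-theories. To obtain this form, take a central self-map which induces $v_n^N$ on the $n$-th Morava K-theory and zero on the others. Its image in $MU_*R$ differs from $v_n^N$ by an element which is nilpotent in every Morava K-theory, including $H\F_p$. That element is nilpotent by \cite[Thm.~3]{HS98}, and \eqref{Eqn:Power} applies.

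\subsection{Lifting through a finite totalization}

\begin{lem}\label{Lem:Lift}
Let $A^\bullet$ be a cosimplicial $\Z$-graded $E_1$-ring spectrum such that $p$ is nilpotent in $\pi_0A^0$. Let $z\in\pi_0A^0$ be a homogeneous cocycle whose image in each $\pi_*A^s$ is central, and let $m\geq0$.
\begin{enumerate}
\item Some $z^{p^j}$ lifts to $\pi_0\Tot_mA^\bullet$.
\item If $y$ and $y'$ are two homogeneous lifts of the same power of $z$, then $y^{p^j}=(y')^{p^j}$ for $j\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
The spectral sequence for $\Tot_mA^\bullet$ is multiplicative and is concentrated in filtrations $0,\dots,m$. Its $E_1$-page is killed by some $p^e$, and $z$ is central there. If a power $z'$ of $z$ survives to $E_s$, then $d_s((z')^{p^e})=0$ by the Leibniz rule. There are finitely many differentials, which proves (1).

For (2), the operator $[y,-]$ raises filtration and so is nilpotent. After raising $y$ and $y'$ to a power of $p$, we may assume that $y$ is central. The difference $y-y'$ has positive filtration and is therefore nilpotent. Now apply \eqref{Eqn:Power}.
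\end{proof}

For a motivic $E_1$-ring $R$, the spectra $\map(S^{2k,k},R)$ form a $\Z$-graded $E_1$-ring spectrum with $\pi_0=\bigoplus_k\pi_{2k,k}R$. We apply the lemma to such graded rings and to their \'etale analogs. Since $\langle-1\rangle=1$ in $\pi_{0,0}MGL$, classes from $\pi_{2k,k}MGL^{\wedge s}$ are central in the homotopy of $MGL^{\wedge s}\wedge R$ for $s\geq1$.

\subsection{The periodicity theorem}

\begin{thm}\label{Thm:Periodicity}
Let $n\geq1$. Every tame finite spectrum $F$ over $\Z$ of type $\geq n$ has a $v_n$-self-map.
\end{thm}

\begin{proof}
Let $R=F\wedge DF$ and $R^\et=R\wedge\one^\et\simeq r_*rR$. We need an element of $\pi_{2k,k}R$ whose image in $MGL_{**}R$ is a power of $v_n$.

\emph{An \'etale self-map.} By Lemma \ref{Lem:Stalks}, the homotopy sheaves of the $r(\Sigma^{-2k,-k}R)$ form a graded sheaf of rings on $\Spec\Z[1/p]$ which is finite locally constant in each degree. Its stalk at the complex point is $\pi_*R(\C)[u^{\pm1}]$, where the central unit $u$ records the weight. The spectrum $F(\C)$ has type at least $n$. Theorem \ref{Thm:HS} thus gives a central element $x_0$ of this stalk, in Chow degree zero, with Hurewicz image $v_n^N$.

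The class $v_n^N$ is a global section of the homotopy of $r(MGL\wedge R)$. So for $\gamma$ in the \'etale fundamental group, $\gamma x_0-x_0$ has trivial Hurewicz image and is nilpotent. The orbit of $x_0$ is finite, so by \eqref{Eqn:Power} some power of $x_0$ is invariant. This power is a global section which is central in every stalk. It defines a cocycle in the Godement resolution to which Lemma \ref{Lem:Lift} applies.

A further power therefore lifts to $\Tot_{N'}$, where $N'$ is the constant of Lemma \ref{Lem:Dimension}(2) for the tame spectrum $\bigvee_k\Sigma^{-2k,-k}R$. Since $D_{N'}\to D_0$ is zero on homotopy, its image in $\Tot_0$ lifts to an element $x\in\pi_{2k,k}R^\et$.

The Hurewicz image of $x$ lies in the homotopy of $MGL\wedge R^\et\simeq r_*r(MGL\wedge R)$. It differs from a power of $v_n$ by a class $\delta$ which vanishes at the complex point, and hence in all stalks by Lemma \ref{Lem:Stalks}. Thus $\delta^{m+1}$ vanishes in $\Tot_m$ of the Godement resolution for every $m$, and $\delta$ is nilpotent by Lemma \ref{Lem:Dimension}(2). By \eqref{Eqn:Power}, we may replace $x$ by a power and assume that its Hurewicz image is exactly a power of $v_n$.

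\emph{Descent to $R$.} By Theorem \ref{Thm:Bound}, the groups $\pi_{a,w}(G\wedge R)$ vanish for $a-2w>b$, say. Choose $m>\max(b,0)$ and put $R_m=\Tot_m(MGL^{\wedge\bullet+1}\wedge R)$. Consider the square of rings
\[
\begin{tikzcd}
R\arrow[r]\arrow[d] & R^\et\arrow[d]\\
R_m\arrow[r] & R_m\wedge\one^\et .
\end{tikzcd}
\]
Its total fiber is $I^{\wedge m+1}\wedge G\wedge R$, which has no homotopy in Chow degree $-1$ by Lemma \ref{Lem:Chow}(1). Therefore any two classes in $\pi_{2k,k}R^\et$ and $\pi_{2k,k}R_m$ with the same image in the lower right corner have a common lift to $R$.

The element $v_n$ is invariant modulo $(p,v_1,\dots,v_{n-1})$, and this ideal acts nilpotently on $MGL\wedge R$. By \eqref{Eqn:Power}, a power of $v_n$ is a cocycle in $\pi_{**}(MGL^{\wedge\bullet+1}\wedge R)$. By Lemma \ref{Lem:Lift}(1), a further power lifts to some $y\in\pi_{**}R_m$. After taking powers, $x$ and $y$ lie over the same power of $v_n$. Apply Lemma \ref{Lem:Lift}(2) to $MGL^{\wedge\bullet+1}\wedge R^\et$. It shows that $x^{p^j}$ and $y^{p^j}$ have the same image in $R_m\wedge\one^\et$ for large $j$. Their common lift is the required self-map.
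\end{proof}

\begin{exm}
Put $M_1=M$, and let $M_{n+1}$ be the cofiber of a $v_n$-self-map of $M_n$. The realization $M(\C)$ has type one, and a $v_n$-self-map realizes to a classical $v_n$-self-map. So $M_n$ is a tame finite spectrum over $\Z$ of type $n$.
\end{exm}

\section{Telescopes at all heights}\label{Sec:All}

In this section $S$ is admissible, and $F$ is a tame finite spectrum over $\Z$ of type $\geq n$, where $n\geq1$. We fix a $v_n$-self-map $v$ of $F$ and write $T=v^{-1}F$.

\subsection{Morava K-theory and its local objects}

Choose polynomial generators of $L_{(p)}$ which include the $v_i$, and let $E=MGL_{(p)}[v_n^{-1}]$. Let $E(n)$ be the $MGL$-module quotient of $E$ by all generators other than $v_1,\dots,v_n$. Motivic Morava K-theory is $K(n)=E(n)/(p,v_1,\dots,v_{n-1})$. By definition of a $v_n$-self-map, we have $MGL\wedge T\simeq E\wedge F$, and $F\to T$ is a $K(n)$-equivalence.

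\begin{lem}\label{Lem:Local}
\mbox{}
\begin{enumerate}
\item The spectra $E$ and $E(n)$ have the same acyclics. So does $KGL_{(p)}$ if $n=1$.
\item If $Z$ is $K(n)$-acyclic, then $E\wedge DF\wedge Z=0$. Hence $F\wedge X$ is $K(n)$-local for every $E$-local spectrum $X$.
\end{enumerate}
\end{lem}

\begin{proof}
For any $Y$, the groups $MGL_{**}Y$ form a comodule over $MU_*MU$. Each theory in (1) is obtained from it by tensoring with a $p$-local Landweber exact $L$-algebra of height $n$ \cite{NSO09}. All such algebras annihilate the same comodules \cite{HSt05}. Smashing with a cellular spectrum commutes with the internal mapping object $\underline{\mathrm{Hom}}(U_+,-)$. So taking $Y=\underline{\mathrm{Hom}}(U_+,Z)$ for all smooth $U$ proves (1).

The elements $p,v_1,\dots,v_{n-1}$ act nilpotently on $E(n)\wedge F\wedge Z$, and the quotient by them is $K(n)\wedge F\wedge Z=0$. So $E(n)\wedge F\wedge Z=0$. Since $DF$ is a retract of $DF\wedge F\wedge DF$, part (2) follows from (1).
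\end{proof}

\subsection{The pullback square}

\begin{thm}\label{Thm:Square}
There is a pullback square in $\SH(S)$
\[
\begin{tikzcd}
T\arrow[r]\arrow[d] & L_{K(n)}F\arrow[d]\\
F\wedge L_n^fS^0\arrow[r] & F\wedge L_nS^0.
\end{tikzcd}
\]
\end{thm}

\begin{proof}
We apply $L_{K(n)}$ to the fiber sequence $G\wedge T\to T\to\one^\et\wedge T$. Since $L_{K(n)}T\simeq L_{K(n)}F$, the theorem follows from the next three claims.

\emph{The spectrum $G\wedge T$ is $K(n)$-local.} It is a filtered colimit of spectra $\Sigma^{-2j,-j}G\wedge F$. By Theorem \ref{Thm:Bound} these are Chow bounded, all with the same bounds. So $G\wedge T$ is Chow bounded, and it is $MGL$-complete by Lemma \ref{Lem:Chow}(1). It is thus the limit of a tower with layers
$$I^{\wedge m}\wedge MGL\wedge G\wedge T\simeq F\wedge(E\wedge I^{\wedge m}\wedge G).$$
These layers are $K(n)$-local by Lemma \ref{Lem:Local}(2).

\emph{We have $\one^\et\wedge T\simeq F\wedge L_n^fS^0$.} Let $Y$ be an $H\F_p$-acyclic classical spectrum, such as $L_n^fS^0$ or $L_nS^0$. Then $G\wedge F\wedge Y=0$ by Lemma \ref{Lem:Chow}(2). Corollary \ref{Cor:Projection} gives
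\begin{equation}\label{Eqn:Etale}
X\wedge F\wedge Y\simeq r_*r(X\wedge F\wedge Y)\qquad\text{for all cellular }X.
\end{equation}
The maps $T\to T\wedge L_n^fS^0\leftarrow F\wedge L_n^fS^0$ are defined over $\Z$. Their Betti realizations are equivalences, since $T(\C)\simeq L_n^fF(\C)$ \cite{Mil92}. By Lemma \ref{Lem:Stalks}, they become equivalences under $r$. The claim follows on applying $r_*$.

\emph{The map $F\wedge L_n^fS^0\to F\wedge L_nS^0$ is a $K(n)$-localization.} Let $C$ be the fiber of $L_n^fS^0\to L_nS^0$. The spectrum $C$ is $L_n^f$-local and acyclic for $MU_{(p)}[v_n^{-1}]$. Therefore
$$MU\wedge F(\C)\wedge C\simeq MU\wedge T(\C)\wedge C\simeq MU_{(p)}[v_n^{-1}]\wedge F(\C)\wedge C=0.$$
By \eqref{Eqn:Etale} and Lemma \ref{Lem:Stalks}, we get $MGL\wedge F\wedge C=0$. So the map is a $K(n)$-equivalence.

To see that its target is local, let $Z\in\SH(S)$ be $K(n)$-acyclic, and let $Z_y$ be the stalk of $rZ$ at a geometric point $y$ of $S^\circ$. Lemmas \ref{Lem:Local}(2) and \ref{Lem:Stalks} give
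$$MU_{(p)}[v_n^{-1}]\wedge DF(\C)\wedge Z_y=0.$$
The classical spectra $MU_{(p)}[v_n^{-1}]$ and $L_nS^0$ have the same Bousfield class \cite{Rav84}\cite{Rav92}. Hence all stalks of $r(L_nS^0\wedge DF\wedge Z)$ vanish. Since $L_nS^0$ is a ring spectrum, there are no nonzero maps from $rZ$ to $r(F\wedge L_nS^0)$. By \eqref{Eqn:Etale} and adjunction, there are none from $Z$ to $F\wedge L_nS^0$.
\end{proof}

\begin{cor}\label{Cor:Dichotomy}
The map $T\to L_{K(n)}F$ is an equivalence if $n=1$ or $S$ has characteristic $p$. In all other cases it is not an equivalence, provided $F$ has type $n$.
\end{cor}

\begin{proof}
Its fiber is $F\wedge C\simeq r_*r(F\wedge C)$. By Lemma \ref{Lem:Stalks}, this vanishes if and only if $S^\circ$ is empty or $F(\C)\wedge C=0$. The last condition holds for $n=1$ by \cite{Mah81}\cite{Mil81}. It fails for $F(\C)$ of type $n\geq2$ by \cite{BHLS23}.
\end{proof}

\section{The Telescope Conjecture at height one}\label{Sec:One}

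Until Theorem \ref{Thm:Main}, we work over $\Z[1/2]$.

\subsection{Recollection of Hermitian K-theory}

We need the following results.
\begin{enumerate}
\item[(K1)] The ring spectrum $KQ$ is cellular, $KQ/\eta\simeq KGL$, and $KQ(\C)\simeq KO$. For odd $g$ there is a ring map $\psi^g$ on $KQ[1/g]$ which realizes to the classical Adams operation. It multiplies the Bott element $\beta\in\pi_{8,4}KQ$ by $g^2g_\epsilon^2$, where $g_\epsilon=1+\frac{g-1}{2}h$ and $h=1+\langle-1\rangle$. See \cite[Thm.~3.4]{RO16} and \cite[Sec.~3]{BH20}.
\item[(K2)] We have $h\eta=0$ \cite{DI13}. There is a splitting $\one[1/2]\simeq\one^+\vee\one^-$, with $\rho$ and $\eta$ nilpotent on $\one^+$ and $\rho$ invertible on $\one^-$. Real realization identifies $\SH(\Z[1/2])[\rho^{-1}]$ with classical spectra \cite{Bac18}, and it takes $KQ[1/2]$ to $KO[1/2]$ \cite[Sec.~3]{BH20}.
\item[(K3)] Let $kw$ be the connective cover of $KW$, and regard $\beta$ as an element of $\pi_{4,0}kw$, so that $kw[\beta^{-1}]=KW$. There is a fiber sequence
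$$\one[\eta^{-1}]_{(2)}\to kw_{(2)}\xrightarrow{\varphi}\Sigma^4kw_{(2)}$$
with $\beta\varphi=\psi^3-1$ \cite[Thm.~4.12]{Bac22}. In particular $\varphi(\beta)=8$.
\end{enumerate}

Let $\mathcal{A}$ be the set of finite $KQ$-acyclic spectra over $\Z[1/2]$. Finite localization \cite{Mil92} gives a cellular idempotent algebra $\Omega=L^f_{\mathcal{A}}\one$. It annihilates $\mathcal{A}$, and the fiber of $\one\to\Omega$ lies in the localizing subcategory generated by $\mathcal{A}$. In particular $\Omega\wedge KQ\simeq KQ$.

Fix $p$ and $g$ as in the introduction. Let $J$ be the fiber of $\psi^g-1$ on $KQ_{(p)}$, and choose a lift $\one\to J$ of the unit. Since $\Omega\wedge J\simeq J$, we obtain a cofiber sequence of $\Omega$-modules
$$\Omega\to J\to Y.$$
We will prove that $Y/p=0$ by examining it modulo $(\rho,\eta)$, then after inverting $\rho$, and then after inverting $\eta$. Note that $Y$ annihilates $\mathcal{A}$. It also annihilates every $Z$ for which $Z\to J\wedge Z$ is an equivalence.

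\subsection{The tame part}

For $p=2$, the following lemma is due to Balderrama--Ormsby--Quigley \cite{BOQ23}.

\begin{lem}\label{Lem:KEq}
The map $\one\to J$ is a $KGL/p$-equivalence.
\end{lem}

\begin{proof}
Since $\eta$ is zero in $KGL$, the $KGL$-module $KGL\wedge KQ$ is a retract of $KGL\wedge KGL$, which is free on generators of bidegree $(0,0)$ \cite{NSO09}. Let $P$ be the $p$-localization of a retract of such a free module. Because $K_0(\Z[1/2])=\Z$, there are natural isomorphisms
$$\pi_{0,0}P\cong\pi_0P(\C),\qquad\pi_{**}(P/p)\cong\pi_0P(\C)\otimes\pi_{**}(KGL/p).$$
The classical sequence
$$0\to\Z/p^2\to KU_0KO/p^2\xrightarrow{\psi^g-1}KU_0KO/p^2\to0$$
is an exact sequence of free $\Z/p^2$-modules \cite{Bou79}. So it remains exact after tensoring with $\pi_{**}(KGL/p)$. Therefore $KGL/p\to KGL\wedge J/p$ is an isomorphism on $\pi_{**}$. Both spectra are cellular, so it is an equivalence.
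\end{proof}

\begin{prop}\label{Prop:Tame}
Let $F$ be a tame finite spectrum over $\Z$ with a $v_1$-self-map $v$. Then $v^{-1}F\simeq J\wedge F$ over $\Z[1/2]$, and $Y\wedge F=0$. In particular $Y\wedge M=0$.
\end{prop}

\begin{proof}
As $\eta$ is nilpotent on $F$, the spectrum $KQ\wedge F$ lies in the thick subcategory generated by the bigraded suspensions of $KGL\wedge F$. By Lemmas \ref{Lem:Local} and \ref{Lem:KEq}, the map $F\to J\wedge F$ is thus a $K(1)$-localization.

The cofiber $F/v$ is tame and $KGL$-acyclic, so it belongs to $\mathcal{A}$. Hence $J\wedge F\simeq J\wedge v^{-1}F$ and $Y\wedge F\simeq Y\wedge v^{-1}F$. Corollary \ref{Cor:Dichotomy} now says that $v^{-1}F\to J\wedge v^{-1}F$ is an equivalence, which proves both assertions. They apply to $M$ by Theorem \ref{Thm:Periodicity}.
\end{proof}

\subsection{The $\rho$-periodic part}

The next construction is a variant of the one used over $\R$ in \cite{BGL22}.

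\begin{lem}\label{Lem:W}
There is a $W\in\mathcal{A}$ whose real realization is a $2$-power torsion finite spectrum of type one.
\end{lem}

\begin{proof}
Since $h\eta=0$, the map $\eta:S^{2,1}\to S^{1,0}$ lifts to a map $\tilde\eta:S^{2,1}\to\one/h$. Let $Q$ be its cofiber. Let $\sigma$ be the cyclic permutation of $Q^{\wedge3}$, and let $W$ be the summand of $Q^{\wedge3}/2$ cut out by the idempotent $1-\frac13(1+\sigma+\sigma^2)$.

The map $\one\to Q$ is an equivalence after inverting $\eta$. Also $KGL\wedge\one/h\simeq KGL/2$, and $\tilde\eta$ maps to the generator of $\pi_{2,1}(KGL/2)=\Z/2$. Indeed, its Betti realization is a lift of $\eta$ to $\pi_2(S^0/2)$, and such a lift is detected in $KU/2$. It follows that $KGL\wedge Q\simeq\Sigma KGL$.

Thus $Q$ becomes invertible over both $\one[\eta^{-1}]$ and $KGL$. A $3$-cycle acts trivially on the cube of an invertible object, since it is a commutator and the automorphism group is abelian. So $W[\eta^{-1}]=0$ and $KGL\wedge W=0$, which gives $KQ\wedge W=0$.

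Real realization sends $h$ to $0$ and $\eta$ to $\pm2$. Hence $KU\wedge Q(\R)\simeq KU\vee\Sigma KU/2$ as $KU$-modules. The third tensor power of this module has three summands $\Sigma KU/2$ which are freely permuted by $\sigma$. Therefore $KU\wedge W(\R)\neq0$, and $W(\R)$ has type one.
\end{proof}

\begin{prop}\label{Prop:Real}
We have $Y/p[\rho^{-1}]=0$.
\end{prop}

\begin{proof}
By (K2), we must show that $Y(\R)/p=0$. Let $p=2$. By Lemma \ref{Lem:W}, the spectrum $Y(\R)$ annihilates a finite spectrum of type one. It therefore annihilates $S^0/2$, by the thick subcategory theorem \cite{HS98}.

Let $p$ be odd, and let $V(1)$ be the cofiber of the Adams self-map of $S^0/p$. The spectrum $\one^-\wedge V(1)$ is finite, and it is $KQ$-acyclic by (K2). So $Y(\R)/p\simeq Y(\R)\wedge v_1^{-1}S^0/p$. The homotopy ring of $KQ_{(p)}(\R)\simeq KO_{(p)}$ is $\Z_{(p)}[\beta^{\pm1}]$ with $|\beta|=4$, and the realization of $\psi^g$ multiplies $\beta^j$ by $g^{2j}$. A self-map of $KO_{(p)}$ is determined by its effect on homotopy groups, so this is the classical $\psi^g$. By \cite{Mil81}\cite{Bou79}, the map $v_1^{-1}S^0/p\to J(\R)\wedge v_1^{-1}S^0/p$ is an equivalence. The result follows.
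\end{proof}

\subsection{The $\eta$-periodic part}

In this subsection $p=2$. Write $A=\one/4$, and recall that the classical mod $4$ Moore spectrum has a unital multiplication.

\begin{lem}\label{Lem:Mu}
For some $k$, there is a map $\mu:\Sigma^{4+k,k}A\to A$ with the following properties.
\begin{enumerate}
\item The cofiber $X$ of $\mu$ is $KW$-acyclic.
\item For $Z=A[\eta^{-1},\mu^{-1}]$, the map $Z\to J\wedge Z$ is an equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\varphi(\beta)=8$, the class $\beta\in\pi_{4,0}(kw\wedge A)$ lifts to $A[\eta^{-1}]$ by (K3). Multiplication by the lift is a self-map of $A[\eta^{-1}]$ which induces $\beta$ on $kw\wedge A$. By compactness, it comes from a self-map $\mu$ of $A$, up to a power of $\eta$. This proves (1).

The maps $\beta:\Sigma^4kw\to kw$ and $kw\to KW$ become equivalences after smashing with $Z$. So the fiber sequence of (K3) gives a map $\one[\eta^{-1}]\to J[\eta^{-1}]$ which lifts the unit and is an equivalence after smashing with $Z$. This lift agrees with our chosen one, because $\pi_{1,0}KW$ is the Balmer--Witt group $W^3(\Z[1/2])$, which vanishes for every Dedekind domain.
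\end{proof}

We cannot conclude at once that $Y$ annihilates $X$, because $X$ is not known to be $KGL$-acyclic. We get around this by splitting off its $\eta$-periodic part after smashing with $\Omega$.

\begin{prop}\label{Prop:Eta}
For $p=2$, we have $Y/2=0$.
\end{prop}

\begin{proof}
Propositions \ref{Prop:Tame} and \ref{Prop:Real} give $Y/(2,\eta)=0$. So $\eta$ acts invertibly on $Y\wedge A$ and on $Y\wedge X$. By Lemma \ref{Lem:Mu}(1), we have $J\wedge X[\eta^{-1}]=0$. It follows that the composite
$$\Sigma^{-1}Y\wedge X\longrightarrow\Omega\wedge X\longrightarrow\Omega\wedge X[\eta^{-1}]$$
is an equivalence. Hence $P=\Omega\wedge X[\eta^{-1}]$ is a retract of $\Omega\wedge X$, and is therefore a compact object among cellular $\Omega$-modules. It is $KQ$-acyclic, since $KQ\wedge P\simeq KW\wedge X$.

By the localization theorem of Neeman and Thomason \cite{Nee92}, there is a finite spectrum $X'$ with $\Omega\wedge X'\simeq P\vee\Sigma P$. Then $KQ\wedge X'\simeq KQ\wedge\Omega\wedge X'=0$, so $X'\in\mathcal{A}$ and $\Omega\wedge X'=0$. Thus $P=0$ and $Y\wedge X=0$.

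Both $\eta$ and $\mu$ now act invertibly on $Y\wedge A$. So $Y\wedge A\simeq Y\wedge Z$, which vanishes by Lemma \ref{Lem:Mu}(2).
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{Thm:Main}
Let $S$ be a quasi-compact quasi-separated scheme over $\Z[1/2]$.
\begin{enumerate}
\item The $KQ$-acyclic objects of $\SH(S)$ form the localizing tensor ideal generated by $\mathcal{A}$. For all $X\in\SH(S)$, we have $L^f_{KQ}X\simeq L_{KQ}X\simeq\Omega\wedge X$.
\item For every prime $p$ and every $k\geq1$, the map $\Omega/p^k\to J/p^k$ is an equivalence.
\end{enumerate}
\end{thm}

\begin{proof}
It suffices to prove (2) over $\Z[1/2]$, where it says that $Y/p=0$. For $p=2$ this is Proposition \ref{Prop:Eta}. For odd $p$, the summand $\one^-\wedge Y/p$ vanishes by Proposition \ref{Prop:Real}. The summand $\one^+\wedge Y/p$ is tame, so it vanishes by Proposition \ref{Prop:Tame}.

Next we show that, over $\Z[1/2]$, the spectrum $\Omega$ lies in the localizing tensor ideal generated by $KQ$. By (2), each $\Omega/p$ does. So it is enough to treat $\Omega_\Q$, and hence $\one_\Q$. The summand $\one^+_\Q$ is a retract of $KGL_\Q\simeq KQ_\Q/\eta$ \cite[Thm.~16.2.13]{CD19}. The summand $\one^-_\Q$ corresponds under (K2) to $H\Q$, which is a retract of $KO_\Q$. This proves the claim, and it persists after base change to $S$.

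Now let $X\in\SH(S)$ be $KQ$-acyclic. By the claim, $\Omega\wedge X=0$. So $X$ is equivalent to its smash product with the fiber of $\one\to\Omega$, and lies in the localizing tensor ideal generated by $\mathcal{A}$. Conversely, every object of this ideal is $KQ$-acyclic. The ideal is generated as a localizing subcategory by the compact objects $F\wedge U_+$, with $F\in\mathcal{A}$ and $U$ smooth of finite presentation over $S$. Hence $L^f_{KQ}\simeq L_{KQ}$.

Finally, let $X$ be arbitrary. The map $X\to\Omega\wedge X$ is a $KQ$-equivalence. Its target receives no nonzero maps from the generators above, because $\mathcal{A}$ is closed under duality and is annihilated by $\Omega$. So it is the $KQ$-localization.
\end{proof}

\section{Exotic Morava K-theories}\label{Sec:Exotic}

We now work with cellular spectra over $\C$ at the prime $2$. The spectra that we test are killed by $2$, so the argument applies equally to the $2$-local and the $2$-complete category.

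\subsection{Recollection of the conjectures}

For $i>j\geq0$, Krause \cite{Kra18} constructed a spectrum $K(\beta_{ij})$ whose homotopy groups are concentrated in the multiples of the bidegree
$$\big(2^{j+1}(2^i-1)-1,\ 2^j(2^i-1)\big).$$
The first of these, $K(\beta_{10})$, is Gheorghe's ring spectrum $K(w_0)$, with homotopy ring $\F_2[\eta^{\pm1}]$ \cite{Ghe17}. One also sets $K(\beta_{i,-1})=K(i)$.

In \cite[Sec.~6.3]{CQ21}, these spectra are ordered by slopes $d_{ij}$, and $L_{mn}$ is localization at the wedge of those with $d_{ij}\geq d_{mn}$.\footnote{The inequality is printed as strict in \cite{CQ21}, but is used in the non-strict form in the examples there. With the strict reading, the pair $(1,0)$ also gives rationalization and must be excluded from Theorem \ref{ThmE}.} The spectrum $K(0)$ comes first and $K(w_0)$ comes second. So the wedge contains $K(w_0)$ unless $(m,n)=(0,-1)$.

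\subsection{Witt theory is a counterexample}

\begin{thm}\label{Thm:Exotic}
Let $K$ be any wedge of spectra $K(\beta_{ij})$ which contains $K(w_0)$. Then $L_K$ is not smashing. In particular, $L^f_K\to L_K$ is not an equivalence.
\end{thm}

\begin{proof}
We first show that $KW$ is $K$-acyclic. For $(i,j)\neq(1,0)$, the class $\eta$ acts by zero on the homotopy of $K(\beta_{ij})$. If $j=-1$, this is because $K(i)$ is an $MGL$-module, and otherwise it holds for degree reasons. So $K(\beta_{ij})\wedge KW=0$.

The map $\mu$ of Lemma \ref{Lem:Mu} is an equivalence on $KW\wedge A$. It raises the degree $a-w$ by four, while the homotopy of $K(w_0)\wedge A\wedge DA$ is concentrated in $|a-w|\leq1$. So $\mu$ is null on $K(w_0)\wedge A$, and therefore $K(w_0)\wedge KW\wedge A=0$. As $2=0$ on $K(w_0)$, we get $K(w_0)\wedge KW=0$.

Next, cellular $\one[\eta^{-1}]$-modules are modules over the endomorphism ring spectrum of $\one[\eta^{-1}]$. By Morel's theorems \cite{Mor12}, this ring spectrum is connective with $\pi_0=W(\C)=\F_2$. Its zeroth Postnikov section corresponds to $K(w_0)$. The Postnikov tower thus exhibits $\one[\eta^{-1}]$ as a limit of extensions of $K(w_0)$-modules, so it is $K$-local.

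If $L_K$ were smashing, then $KW=\one[\eta^{-1}]\wedge KQ$ would be $K$-local as well as $K$-acyclic. This is impossible, since $KW\neq0$. The last assertion follows because finite localizations are smashing.
\end{proof}

\begin{rem}
The acyclicity of $KW$ also disproves the equalities of Bousfield classes $\langle kw\rangle=\langle K(0)\vee K(w_0)\rangle$ and $\langle KW\rangle=\langle K(w_0)\vee K(1)\rangle$ conjectured in \cite{CQ21}. Theorem \ref{Thm:Exotic} concerns the localization functors. It does not decide the weaker formulation in \cite{CQ21} which compares only their values on the sphere.
\end{rem}

\end{document}
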